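\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\pto}{\rightharpoonup}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\f}{\mathsf}
\newcommand{\Ctwo}{\mathrm{C}^2}
\newcommand{\pat}{\mathit{pat}}
\newcommand{\lp}{\mathit{loop}}
\newcommand{\Proot}{P_{\mathrm{root}}}

\title{Separation Logic Modulo Two-Variable Theories:\\
Counting with Reachability Is Decidable on Finite Heaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
When separation logic is combined with SMT theories, the theory usually constrains variables and data but cannot quantify over pointers. We give a decision procedure for a combination in which both sides speak about the same pointer fields. One side has list segments, trees and graphs over any number of fields. The other is two-variable first-order logic with counting quantifiers, reachability along regular paths, and Presburger constraints on cardinalities. The core result is that finite satisfiability is decidable for this two-variable logic. In particular, two-variable logic with counting remains decidable in the finite with any number of lists or forests, where the known limit was two. Finite satisfiability for the description logic $\mathcal{ZOIQ}$ is decidable as well. The proof counts models. Anticommuting variables cancel the heaps that contain a forbidden cycle, and the number of remaining heaps obeys a computable recurrence, which can be tested for zero.
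\end{abstract}

\section{Introduction}

Verifiers for pointer programs need two kinds of reasoning. Separation logic describes the shape of linked structures, and SMT solvers handle the values stored in them. Navarro P\'erez and Rybalchenko~\cite{NR13} joined the two in a decision procedure for entailments $\Pi\land\Sigma\to\Pi'\land\Sigma'$, where $\Sigma,\Sigma'$ consist of pointers and list segments and $\Pi,\Pi'$ come from any decidable theory. They left open a combination in the style of Nelson and Oppen, which must cope with Boolean combinations of spatial formulas. Piskac, Wies and Zufferey~\cite{PWZ13} later supplied one for lists.

In these combinations the theory does not quantify over pointers. This matters for overlaid data structures~\cite{LYP11}. An object in a cache may lie at once on a hash chain, a recency list and a list of dirty objects. The invariant has to say which objects these lists share, where they run in parallel, and which pointers are inverse to each other. Such statements can be written in $\Ctwo$, first-order logic with two variables and counting quantifiers, which is decidable~\cite{GOR97,PST97,Pra05}. However, $\Ctwo$ cannot say that a field forms a list. Charatonik and Witkowski~\cite{CW16} proved that finite satisfiability stays decidable when two relations are required to be lists or ranked forests. To our knowledge the case of three lists has been open, even without counting quantifiers.

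In this paper we prove decidability for any number of lists and forests, and for more. We extend $\Ctwo$ with formulas stating that a path from a given regular language starts at an element. The steps of the path are described by formulas of the logic itself, and the construct may be negated and nested. We also allow Presburger constraints on the sizes of definable sets. Finite satisfiability of this logic is decidable (Theorem~\ref{thm:main}). It follows that separation logic with lists, trees and graphs over several fields is decidable modulo this logic together with any SMT theory (Theorem~\ref{thm:sl}).

The method is to count models instead of constructing one. After a normalisation, a model is a graph assembled from finitely many kinds of tiles, in which a deterministic walk has no cycle. We show that the number of such graphs with $n$ tiles is a Gaussian moment $\Ex[\Proot P^n]$ of polynomials in commuting and anticommuting variables. These moments satisfy a linear recurrence with polynomial coefficients. Hence a computable number of terms decides whether all of them vanish.

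The procedure has elementary complexity. We do not determine the exact complexity, we do not treat infinite models, and we report no implementation.

Section~\ref{sec:ill} illustrates the difficulty and the method, and Section~\ref{sec:pre} defines the logics. Section~\ref{sec:proc} describes the procedure, and Section~\ref{sec:proofs} contains the proofs. Section~\ref{sec:cons} draws consequences, and Section~\ref{sec:end} concludes.

\paragraph{\bfseries Related work}

The closest result is that of Charatonik and Witkowski~\cite{CW16}. Two-variable logic with two successor relations was studied earlier by Manuel~\cite{Man10}. Kotek, \v{S}imkus, Veith and Zuleger~\cite{KSVZ15} allow many reachability assertions in a description logic, but restrict how they may overlap. Kotek, Veith and Zuleger~\cite{KVZ16} combine $\Ctwo$ with monadic second-order logic on one substructure of bounded treewidth. Jung, Lutz and Zeume~\cite{JLZ20} decide description logics with nominals, inverses and functional roles in which the expressions under a Kleene star are restricted. Theories that share only sets, and no pointers, can be combined through cardinalities~\cite{WPK09}. Our result places no restriction on overlap, on treewidth or on the regular expressions.

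On the side of separation logic, entailment between user-defined predicates is decidable for a class of bounded treewidth~\cite{IRS13}. It becomes undecidable when even weak theories are used inside the definitions~\cite{EP22}. Our spatial predicates are built in, but their models have unbounded treewidth. We translate them using footprints, as in~\cite{PWZ13}.

Several ingredients are borrowed. Star types, distinguished elements of rare types, and colourings that separate neighbours come from Pratt-Hartmann's analysis of $\Ctwo$~\cite{Pra05}. Cancelling closed loops with anticommuting variables is a device from physics~\cite{PS80}, closely related to the matrix-tree theorem~\cite{Abd04}. Van Bremen and Ku\v{z}elka~\cite{BK21} used that theorem to count two-variable models with one tree. Gessel~\cite{Ges90} obtained recurrences for counting regular graphs. Our derivation of a recurrence follows the elimination method of Lipshitz and Zeilberger~\cite{Lip88,Zei90}. Zero tests for such sequences were used to decide language inclusion by Bostan, Carayol, Koechlin and Nicaud~\cite{BCKN20}. What we add is a reduction of the whole logic to graphs of bounded degree, and a single moment formula that accounts for all overlapping reachability constraints at once.

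\section{Illustration}\label{sec:ill}

We first show what goes wrong with three lists. Consider fields $f_0,f_1,f_2$, with indices modulo~3, and let $\Sigma$ say that each field forms a cyclic list through~$a$:
\[
\Sigma \;=\; \mathop{\ast}_{i}\;\bigl(\f{next}_{f_i}(a,b_i)\ast\f{lseg}_{f_i}(b_i,a)\bigr).
\]
Let $\Pi$ say that every object has all three fields, that every pointer joins a set $A$ to its complement, and that
\[
\forall x\,\forall y.\; A(x)\to\bigl(f_{i+1}(x,y)\leftrightarrow f_i(y,x)\bigr)\qquad\text{for each } i .
\]
Then $\Pi\land\Sigma$ entails that $n=|A|$ is odd. Indeed, $f_i$ restricts to a bijection $\sigma_i$ from $A$ to its complement, and it returns to $A$ by $\sigma_{i+1}^{-1}$. So each of the three permutations $\sigma_{i+1}^{-1}\sigma_i$ is an $n$-cycle. Their product is the identity, and comparing signs gives $(-1)^{3(n-1)}=1$.

For even $n$, the formula $\Pi$ is satisfiable and any two of the fields can be made into single cycles. A procedure that solves the local constraints first, and then repairs the lists by exchanging pointers, must therefore fail on this example.

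Our procedure does not search for arguments of this kind. To see what it does, consider one field that permutes a root and $n$ further objects. We want the number of permutations in which every object reaches the root. We sum over all permutations and over all ways to \emph{mark} some of the cycles that miss the root, with a factor $-1$ for each marked cycle. A permutation with $\ell$ such cycles contributes $(1-1)^\ell$, which is $1$ if $\ell=0$ and $0$ otherwise.

Now we choose the marked objects first. Exchanging the targets of two marked pointers changes the number of marked cycles by one. Hence all terms with two or more marked objects cancel. What remains is
\[
(n+1)!-n\cdot n!\;=\;n!\,,
\]
which is the right answer. In the notation of Section~\ref{sec:proc}, this computation reads
\[
\Ex\bigl[z\bar z\,(z\bar z-\zeta\bar\zeta)^n\bigr]=n!\,.
\]
The commuting variables $z,\bar z$ are the two ends of an unmarked pointer, and the anticommuting variables $\zeta,\bar\zeta$ are the ends of a marked one. When several lists share a pointer, it is marked by a set of lists, and its variables anticommute if that set has odd size. The formula keeps its shape.

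\section{Preliminaries}\label{sec:pre}

We write $X\pto Y$ for partial functions. A partial function from a finite set to itself is \emph{acyclic} if it has no cycle, so that iteration from any point eventually stops. All structures are finite and nonempty.

We use one external result~\cite{GS66}: a subset of $\mathbb N^d$ defined by a Presburger formula is effectively a finite union of \emph{linear sets} $b+\mathbb Np_1+\dots+\mathbb Np_r$, with $b,p_j\in\mathbb N^d$.

\paragraph{\bfseries Assertions}

A signature consists of constants and of unary and binary relation symbols. \emph{Formulas} use two variables $x,y$ and are generated by
\[
\varphi ::= \text{atom}\mid\lnot\varphi\mid\varphi\land\varphi\mid\exists^{\ge k}v.\,\varphi\mid\langle\mathcal A\rangle(v)
\qquad (v\in\{x,y\},\ k\ge1).
\]
Atoms include equalities. In the last case, $\mathcal A$ is a finite automaton whose transitions are labelled with formulas, and the only free variable is $v$. The formula $\langle\mathcal A\rangle$ holds at an element $u_0$ if there are an accepting run with labels $\psi_1,\dots,\psi_n$, where $n\geq0$, and elements $u_1,\dots,u_n$, such that $\psi_i$ holds at $(x,y)=(u_{i-1},u_i)$ for every $i$. A path can thus move forwards or backwards along any definable relation, and it can perform a test by using a label that implies $x=y$. Without $\langle\mathcal A\rangle$, the logic is $\Ctwo$.

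If at most $x$ is free in $\varphi$, then $\#\varphi$ is the number of elements that satisfy it. An \emph{assertion} has the form $\Phi(\#\varphi_1,\dots,\#\varphi_r)$ for a Presburger formula $\Phi$. Assertions are closed under Boolean operations. A sentence $\varphi$ is identified with the assertion $\#\varphi\ge1$.

\paragraph{\bfseries Syntax of separation logic}

Fix a finite set $F$ of fields and a background theory $T$, with an integer sort for addresses and a sort for data. We assume that the formulas of $T$ include equalities, are closed under Boolean operations and substitution of variables, and have decidable satisfiability. Finitely many integer variables $a,b,\dots$ are designated as pointer variables. \emph{Spatial formulas} are
\[
\Sigma ::= \f{emp}\mid\f{next}_f(a,b)\mid\f{tree}_G(a,b)\mid\f{graph}_G(a,b)\mid\Sigma\ast\Sigma\mid\Sigma\uplus\Sigma ,
\]
where $f\in F$ and $\emptyset\ne G\subseteq F$. In $\f{tree}$ and $\f{graph}$, the second argument plays the role of nil. We write $\f{lseg}_f$ for $\f{tree}_{\{f\}}$.

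A \emph{side condition} $\Pi$ is a Boolean combination of formulas of two kinds.
\begin{itemize}
\item Formulas of $T$. They may contain terms $\mathit{data}(a)$ for pointer variables $a$.
\item Assertions. Their constants are the pointer variables. Their relations are the fields, uninterpreted relations, and unary atoms $\theta(\mathit{data}(x))$, where $\theta$ is a formula of $T$ with one distinguished variable.
\end{itemize}

\paragraph{\bfseries Semantics of separation logic}

An interpretation consists of a finite nonempty set $V\subseteq\mathbb Z$ of objects, a model of $T$ with a stack that sends pointer variables into $V$, a data value for each object, the uninterpreted relations on $V$, and a heap $h\colon V\times F\pto V$. Assertions quantify over $V$, and $f(x,y)$ means $h(x,f)=y$. Each \emph{cell} $(u,f)$ is a separate resource, so different fields of one object may belong to different conjuncts. We use the same letter for a pointer variable and its value.

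The formula $\f{emp}$ holds of the empty heap, and $\f{next}_f(a,b)$ holds of the heap $\{(a,f)\mapsto b\}$. The formula $\Sigma_1\uplus\Sigma_2$ holds if $h=h_1\cup h_2$ with $h_i$ satisfying $\Sigma_i$; this is the overlapping conjunction of~\cite{HV13}. The formula $\Sigma_1\ast\Sigma_2$ also requires $h_1$ and $h_2$ to be disjoint. Trees are defined inductively by
\[
\f{tree}_G(a,b)\equiv(a=b\land\f{emp})\lor\Bigl(a\ne b\land\exists\bar c.\mathop{\ast}_{f\in G}\bigl(\f{next}_f(a,c_f)\ast\f{tree}_G(c_f,b)\bigr)\Bigr).
\]
Let $\mathit{Reach}_G(a,b)$ be the set of objects reachable from $a$ along fields in $G$ by a path that does not contain $b$. Then $\f{graph}_G(a,b)$ holds if the domain of $h$ is $\mathit{Reach}_G(a,b)\times G$.

The logic of~\cite{NR13} is obtained by taking one field and no assertions.

\section{Decision procedure for two-variable theories with reachability}\label{sec:proc}

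The procedure is shown in Figure~\ref{fig:alg}. We describe its components in turn, and prove the statements in Section~\ref{sec:proofs}.

\begin{figure}[t]
\begin{tabbing}
\quad\=\quad\=\quad\=\kill
\textbf{function} $\mathit{satisfiable}(\alpha)$\\
\> $\mathcal S :=$ the pointer system of the assertion $\alpha$ \` (Proposition~\ref{prop:normal})\\
\> \textbf{for each} tile problem $(t_0,\mathcal T)$ of $\mathcal S$ \textbf{do} \` (Proposition~\ref{prop:tiles})\\
\>\> compute the polynomials $\Proot$ and $P$ \` (Proposition~\ref{prop:moment})\\
\>\> compute the bound $B$ \` (Proposition~\ref{prop:bound})\\
\>\> \textbf{if} $\Ex[\Proot P^n]\ne0$ for some $n<B$ \textbf{then return} true\\
\> \textbf{return} false
\end{tabbing}
\caption{Satisfiability by counting}\label{fig:alg}
\end{figure}

\paragraph{\bfseries Pointer systems}

The first step isolates the one condition that depends on paths. A \emph{pointer system} consists of
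\begin{itemize}
\item a finite set $\Lambda$ of \emph{labels} and a finite nonempty set $Q$ of \emph{states};
\item a set $\lp(a)\subseteq Q$ for each label $a$;
\item a set of \emph{allowed patterns} $(a,b,J,J')\in\Lambda^2\times2^Q\times2^Q$, closed under the \emph{reversal} that sends this pattern to $(b,a,J',J)$;
\item a partial function $\delta\colon\Lambda\times Q\pto Q$;
\item a Presburger formula $\Phi$ with one free variable for each label.
\end{itemize}
Consider a finite nonempty set $V$, a labelling $\lambda\colon V\to\Lambda$, and functions $f_q\colon V\to V$ for $q\in Q$. For $u\ne v$ put
\[
\pat(u,v)=\bigl(\lambda(u),\,\lambda(v),\,\{q\mid f_q(u)=v\},\,\{q\mid f_q(v)=u\}\bigr).
\]
A pattern is \emph{silent} if both of its sets are empty. The \emph{walk} is the partial function on $V\times Q$ that moves from $(u,q)$ to $(f_q(u),\delta(\lambda(u),q))$ whenever $\delta(\lambda(u),q)$ is defined. These data form a \emph{solution} if
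\begin{enumerate}
\item $f_q(u)=u$ holds exactly when $q\in\lp(\lambda(u))$;
\item $\pat(u,v)$ is allowed for all $u\neq v$;
\item the numbers $|\lambda^{-1}(a)|$ satisfy $\Phi$; and
\item the walk is acyclic.
\end{enumerate}

\begin{proposition}\label{prop:normal}
From an assertion one can compute a pointer system that has a solution if and only if the assertion has a finite model.
\end{proposition}

\paragraph{\bfseries Tiles}

The second step passes to graphs of bounded degree. Fix a finite set of \emph{colours} and a finite ordered set $W$ of \emph{wires}, each declared forward or backward. A \emph{tile} has a finite sequence of \emph{ports}. Each port has a colour and is positive or negative. An \emph{end} of the tile is a pair $(p,w)$ of a port and a wire. It is an \emph{exit} if $p$ is positive and $w$ forward, or if $p$ is negative and $w$ backward. Otherwise it is an \emph{entry}. Finally, the tile has a partial function $\mu$ from its entries to its exits.

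Take a sequence of tiles, with a separate copy at each position. An \emph{assembly} of the sequence is a perfect matching of all ports, in which each pair, or \emph{edge}, consists of a positive and a negative port of the same colour. For each wire $w$, an edge $\{p,p'\}$ links $(p,w)$ with $(p',w)$, and so links an exit with an entry. Applying $\mu$ and then following the link is a partial function on entries. Its cycles are the \emph{cycles of the assembly}, and the assembly is acyclic if there are none.

A \emph{tile problem} is a pair $(t_0,\mathcal T)$ of a \emph{root} tile and a finite set of tiles. Let $N(n)$ be the number of acyclic assemblies of $t_0,t_1,\dots,t_n$, summed over all $(t_1,\dots,t_n)\in\mathcal T^n$. The problem is \emph{solvable} if $N(n)\ne0$ for some $n\geq 0$.

\begin{proposition}\label{prop:tiles}
From a pointer system one can compute finitely many tile problems such that the system has a solution if and only if one of the problems is solvable.
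\end{proposition}

\paragraph{\bfseries Counting}

A \emph{marking} $\tau$ of a tile is a set of entries on which $\mu$ is defined and injective. These entries and their images are the \emph{marked ends}. The \emph{marked colour} of a port $p$ of colour $e$ is $c=(e,J)$, where $J$ is the set of wires $w$ with $(p,w)$ marked. It is even or odd according to $|J|$. The \emph{block} of $p$ is the list of its marked ends, in the order of $W$.

For every pair $c=(e,J)$ of a colour and a set of wires, take two variables $z_c$ and $\bar z_c$ with the parity of $|J|$. We work in the $\mathbb Q$-algebra that they generate, where odd variables anticommute with each other and even variables commute with everything.

We define a linear functional $\Ex$ on this algebra. A \emph{pairing} of a word in the variables is a perfect matching of its positions that joins each occurrence of $z_c$ to an occurrence of $\bar z_c$. Rearrange the word into consecutive matched pairs, each in the order $z_c\bar z_c$. The \emph{sign} of the pairing is the sign of the permutation that this induces on the odd letters. It does not depend on the order of the pairs. The value of $\Ex$ on the word is the sum of the signs of all its pairings. Swapping two adjacent letters negates every term if both are odd, and changes nothing otherwise. So $\Ex$ is well defined on the algebra. Explicitly,
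\begin{equation}\label{eq:wick}
\Ex\Bigl[\prod_c(z_c\bar z_c)^{n_c}\Bigr]=\prod_c n_c!\qquad\text{if $n_c\le1$ for all odd $c$,}
\end{equation}
and $\Ex$ vanishes on every monomial in which some $z_c$ and $\bar z_c$ have different degrees.

We need two further signs. Both are well defined because permuting pairs of items as units is an even permutation.
\begin{itemize}
\item For a marking $\tau$, list the marked ends as consecutive pairs (entry, its image under $\mu$). Let $s(\tau)$ be the sign of the permutation between this list and the concatenation of the blocks of the ports.
\item For an edge whose two ports have marked colour $c$, list the block of the positive port and then that of the negative port. Let $s(c)$ be the sign of the permutation between this list and a list of the linked pairs (exit, entry).
\end{itemize}
The monomial $M(\tau)$ is $s(\tau)$ times the product, over the ports in order, of $s(c)z_c$ for a positive port and $\bar z_c$ for a negative port, where $c$ is the marked colour of the port. It contains an even number of odd letters, since the number of marked ends is even. Let $\Proot$ be the sum of $M(\tau)$ over all markings of $t_0$. Let $P$ be the sum of $M(\tau)$ over all markings of all tiles in $\mathcal T$.

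\begin{proposition}\label{prop:moment}
$N(n)=\Ex[\Proot P^n]$ for all $n\ge0$.
\end{proposition}

\begin{proposition}\label{prop:bound}
From $\Proot$ and $P$ one can compute a number $B$ such that, if $\Ex[\Proot P^n]=0$ for all $n<B$, then $\Ex[\Proot P^n]=0$ for all $n$.
\end{proposition}

\paragraph{\bfseries Deciding and proving}

The four propositions give the main result, and with it the combination with separation logic.

\begin{theorem}\label{thm:main}
It is decidable, in elementary time, whether an assertion has a finite model.
\end{theorem}

\begin{theorem}\label{thm:sl}
Satisfiability is decidable for Boolean combinations of spatial formulas and side conditions. In particular, the validity of $\Pi\land\Sigma\to\Pi'\land\Sigma'$ is decidable.
\end{theorem}

\section{Proofs of correctness}\label{correctness}\label{sec:proofs}

We follow the order of the previous section.

\paragraph{\bfseries Pointer systems}

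\begin{proof}[of Proposition~\ref{prop:normal}]
Replace each constant by a unary predicate constrained to have one element, and rewrite atoms accordingly. For example, $r(x,a)$ becomes $\exists y.\,A(y)\land r(x,y)$.

Next, replace quantifiers and automata, innermost first, by fresh unary predicates. Each replacement adds axioms, which are universally quantified over $x$ and $y$. Up to exchanging the two variables there are two cases.

Suppose $X(x)$ replaces $\exists^{\ge k}y.\,\psi$, with $\psi$ already quantifier-free. Add states $q_1,\dots,q_k$, on which $\delta$ is undefined, and the axioms
\begin{align*}
X(x)\land f_{q_i}(x)=y\;&\to\;\psi\land\textstyle\bigwedge_{j\ne i}f_{q_j}(x)\ne y &&(1\le i\le k),\\
\lnot X(x)\land\psi\;&\to\;\textstyle\bigvee_{i<k}f_{q_i}(x)=y .
\end{align*}
Functions satisfying these axioms exist exactly when $X$ has the intended meaning.

Suppose we replace $\langle\mathcal A\rangle(x)$, where the labels of $\mathcal A$ are already quantifier-free. Add fresh copies of the states of $\mathcal A$ to $Q$. Introduce a predicate $X_q$ for each state and a predicate $Y_e$ for each transition that leaves a non-final state. The replacement is $X_{q_0}(x)$, with $q_0$ initial. The axioms are as follows.
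\begin{enumerate}
\item $X_q(x)$ holds for final $q$, and $\psi\land X_{q'}(y)\to X_q(x)$ holds for each transition $(q,\psi,q')$.
\item For non-final $q$, at most one $Y_e(x)$ holds among the transitions $e$ leaving $q$, and one holds if and only if $X_q(x)$.
\item $Y_e(x)\land f_q(x)=y\to\psi\land X_{q'}(y)$ holds for each such transition $e=(q,\psi,q')$.
\end{enumerate}
At an element satisfying $Y_e$, with $e=(q,\psi,q')$, let $\delta$ send $q$ to $q'$. Leave $\delta$ undefined in all other cases.

By the first axiom, $X_q(u)$ holds whenever an accepting path starts at $(u,q)$. Conversely, suppose that $X_q(u)$ holds and the walk is acyclic. By the other two axioms, the walk from $(u,q)$ follows transitions of $\mathcal A$ and can stop only in a final state. So it is an accepting path, and $X_q$ has the intended meaning. In any structure, the axioms and acyclicity can be met by letting $Y_e$ and $f_q$ select the first step of a shortest accepting path.

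The conjunction of all axioms has the form $\forall x\forall y.\,\beta(x,y)$ with $\beta$ quantifier-free. Add a dummy state if $Q$ is empty. A label is an assignment of truth values to the one-variable atoms, including $r(x,x)$ and $f_q(x)=x$, that satisfies $\beta(x,x)$. It determines $\lp$, $\delta$ and the truth of each counted formula $\varphi_i$. Hence the cardinality constraints become a Presburger formula on the numbers of labels.

Allow a pattern if it can be completed, by truth values for the remaining atoms $r(x,y)$ and $r(y,x)$, so that $\beta(x,y)\land\beta(y,x)$ holds with $x\ne y$. A model of the assertion then yields a solution. A solution yields a model by choosing one such completion for each unordered pair. \qed
\end{proof}

\paragraph{\bfseries Tiles}

In a solution, many pointers may have the same target. We first confine this to a bounded set of targets. An \emph{arc} is a pair $(u,v)$ with $u\ne v$ and $v=f_q(u)$ for some $q$. Two elements are \emph{neighbours} if there is an arc between them in either direction. Put
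\[
m=|Q|,\qquad \kappa=(4m+1)|\Lambda|,\qquad \Delta=2m+m\kappa+m^2\kappa .
\]

\begin{lemma}\label{lem:hubs}
If a pointer system has a solution, then it has one with a nonempty set $K\subseteq V$ of at most $\kappa$ elements such that
\begin{enumerate}
\item every element outside $K$ has at most $\Delta$ neighbours, and
\item if labels $a$ and $b$, possibly equal, both occur outside $K$, then the silent pattern $(a,b,\emptyset,\emptyset)$ is allowed.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a solution. For each label, put $4m+1$ elements with that label into $K$, or all of them if there are fewer. Among the solutions with this $V$ and $\lambda$, choose one with the fewest arcs that end outside $K$.

Let $v\notin K$. Call an arc $(u,v)$ \emph{fixed} in any of the following cases.
\begin{itemize}
\item $(v,u)$ is an arc. This holds for at most $m$ elements $u$.
\item $(k,u)$ is an arc for some $k\in K$. This holds for at most $m\kappa$ elements $u$.
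\item A walk starting in $K\times Q$ makes a move from $u$ to $v$. There are at most $m\kappa$ such walks. By acyclicity each visits $v$ at most $m$ times, so this holds for at most $m^2\kappa$ elements $u$.
\end{itemize}
Suppose some arc $(u,v)$ is not fixed. As $v\notin K$, the set $K$ has $4m+1$ elements with label $\lambda(v)$. One of them, say $k$, is different from $u$ and is not the target of an arc from $u$. Since $(u,v)$ is not fixed, neither $(k,u)$ nor $(v,u)$ is an arc.

Redirect to $k$ all pointers from $u$ to $v$. This exchanges $\pat(u,v)$ with $\pat(u,k)$, and likewise their reversals, and changes no other pattern. The walks starting in $K\times Q$ are unchanged, so they still stop. A cycle would have to use a redirected move, and would therefore meet $K\times Q$, which is impossible. We obtain a solution with fewer arcs ending outside $K$, a contradiction. So all arcs into $v$ are fixed. At most $m$ arcs leave $v$, and the first claim follows.

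For the second claim, each of the labels $a$ and $b$ occurs at least $4m+2$ times. Choose disjoint sets of $2m+1$ elements with label $a$ and with label $b$. There are $(2m+1)^2$ pairs between these sets but at most $2m(2m+1)$ arcs. So some pair has a silent pattern. \qed
\end{proof}

\begin{proof}[of Proposition~\ref{prop:tiles}]
\emph{Decorations.} Take a solution and a set $K$ as in Lemma~\ref{lem:hubs}. We attach a tag and a rank vector to each element.

The elements of $K$ receive distinct \emph{names} from a fixed set of size $\kappa$ as their tags. The other elements receive \emph{numeric} tags in $\{1,\dots,\Delta^2+1\}$. These are chosen greedily so that two elements outside $K$ have different tags whenever they are neighbours or have a common neighbour outside $K$.

The rank $\rho_u(q)\in\{0,\dots,m\kappa\}$ is the number of points of $K\times Q$ on the walk from $(u,q)$, including its start. Ranks satisfy the following condition.
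\begin{itemize}
\item[$(\ast)$] If the walk moves from $(u,q)$ to $(v,q')$, then $\rho_u(q)\ge\rho_v(q')$, and the inequality is strict if $u\in K$.
\end{itemize}
Conversely, if any ranks satisfy $(\ast)$, then no cycle meets $K\times Q$.

A \emph{decorated label} consists of a label, a tag and a rank vector. A \emph{decorated pattern} is a pattern with decorated labels. A decorated label of $u$ determines the moves from $u$ to itself. Call it \emph{admissible} if these moves satisfy $(\ast)$ and form no cycle. A decorated pattern of $(u,v)$ determines the moves between $u$ and $v$. Call it admissible if its two labels are admissible, its underlying pattern is allowed, and these moves satisfy $(\ast)$. There are finitely many decorated labels and patterns.

\smallskip
\emph{Frames and stars.} A \emph{frame} consists of
\begin{itemize}
\item a nonempty set $K$ of names, each with an admissible decorated label that has this name as its tag;
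\item admissible patterns between these decorated labels for all pairs of distinct names, consistent with reversal; and
\item a set $\Lambda'\subseteq\Lambda$ such that $(a,b,\emptyset,\emptyset)$ is allowed for all $a,b\in\Lambda'$.
\end{itemize}
A \emph{star} for the frame consists of
\begin{itemize}
\item an admissible decorated label $\ell$, with a numeric tag and with label $a\in\Lambda'$;
\item an admissible pattern from $\ell$ to the decorated label of each $k\in K$; and
\item a set of non-silent admissible patterns, called \emph{rays}, from $\ell$ to decorated labels whose tags are numeric, pairwise distinct, and different from the tag of $\ell$.
\end{itemize}
We require each $q\in Q$ to occur exactly once among $\lp(a)$ and the third components of all these patterns. Thus a star names a unique target for each pointer. There are finitely many frames and stars.

\smallskip
\emph{The tile of a star.} The colours are the decorated patterns that lead from a smaller numeric tag to a larger one. The tile has one port for each ray. If the ray is a colour, the port is positive and has that colour. Otherwise the port is negative, and its colour is the reversal of the ray.

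There is one forward and one backward wire for each state. So each port has one entry and one exit for each $q\in Q$. To define $\mu$ on an entry for $q$, start the walk in state $q$ at the centre of the star and follow it while it stays at the centre. If it stops or moves to $K$, then $\mu$ is undefined. If it moves along a ray and arrives in state $q'$, then $\mu$ gives the exit for $q'$ at the port of that ray. One of these cases occurs because $\ell$ is admissible.

Let $x_t$ be the number of copies of the tile $t$. We impose two Presburger conditions on these numbers. First, the labels of $K$ and of the copies together must satisfy $\Phi$. Second, for all $k\in K$ and $q\in Q$, exactly one element must be declared to be $f_q(k)$. This element may be $k$ itself, by its label; another name, by the frame; or a copy, by its pattern with $k$.

\smallskip
\emph{Correctness.} We claim that the pointer system has a solution if and only if, for some frame, there is an acyclic assembly of these tiles that meets the two conditions.

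Given a decorated solution, let $\Lambda'$ be the set of labels that occur outside $K$. Take the star of each element outside $K$ and join neighbours by edges. A cycle of this assembly would trace a cycle of the walk, so there is none.

Conversely, given such an assembly, let $V$ consist of $K$ and the copies. The rays of a star lead to distinct tags, none equal to its own. Hence no edge joins a copy to itself, and two copies are joined by at most one edge. Give two joined copies the pattern specified by their edge, and two copies that are not joined the silent pattern. The remaining patterns are given by the frame and the stars. All these patterns are allowed, and they define total functions $f_q$.

Every move satisfies $(\ast)$, so a cycle of the walk must avoid $K$. By admissibility it cannot stay at one element. Its moves between distinct elements would then trace a cycle of the assembly. So the walk is acyclic, and we have a solution.

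\smallskip
\emph{Removing the conditions.} For each frame, write the set of vectors $(x_t)$ that meet the conditions as a finite union of linear sets. Fix one of them, $b+\mathbb Np_1+\dots+\mathbb Np_r$. Give each tile $t$ an extra positive port with a new colour $e_t$. Add a root tile with $b(t)$ negative ports of colour $e_t$, for every $t$. For each $j$, add a tile with $p_j(t)$ negative ports of colour $e_t$, for every $t$. Leave $\mu$ undefined on all new entries.

The new ports can be matched, using one root and some number of the added tiles, exactly when $(x_t)$ lies in the linear set. They create no cycle. This gives one tile problem for each frame and each linear set. \qed
\end{proof}

\paragraph{\bfseries Counting}

\begin{proof}[of Proposition~\ref{prop:moment}]
Fix an assembly. Call a choice of markings for its tiles \emph{consistent} if the two ports of every edge have the same marked colour. In that case the step function on entries maps marked entries injectively to marked entries. So the marked entries form a union of cycles. Conversely, every union of cycles is the set of marked entries of exactly one consistent choice.

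Distinct cycles are disjoint. If the assembly has $\ell$ cycles, it follows that
\begin{equation}\label{eq:ie}
\sum_{\text{consistent choices}}(-1)^{\text{number of marked cycles}}=(1-1)^{\ell},
\end{equation}
which is $1$ if the assembly is acyclic and $0$ otherwise.

Now expand $\Proot P^n$ into products $M(\tau_0)M(\tau_1)\cdots M(\tau_n)$, one for each sequence of marked tiles. The letters of such a product correspond to the ports. Its pairings are exactly the assemblies for which these markings are consistent. Fix one pairing, with sign $\varepsilon$. Its contribution to $\Ex[\Proot P^n]$ is
\begin{equation}\label{eq:sign}
\varepsilon\cdot\prod_{i=0}^n s(\tau_i)\cdot\prod_{\text{edges}}s(c).
\end{equation}
By~\eqref{eq:ie}, it suffices to show that~\eqref{eq:sign} equals $(-1)^{\text{number of marked cycles}}$.

Consider four lists of all marked ends.
\begin{itemize}
\item $L_1$ lists the pairs (entry, its image under $\mu$), tile by tile.
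\item $L_2$ lists the blocks of the ports, tile by tile.
\item $L_3$ lists the blocks edge by edge, with the positive port first.
\item $L_4$ lists the linked pairs (exit, entry), edge by edge.
\end{itemize}
The permutation from $L_1$ to $L_2$ has sign $\prod_i s(\tau_i)$. The permutation from $L_2$ to $L_3$ moves whole blocks. Swapping two adjacent blocks is odd exactly when both have odd length, so its sign is $\varepsilon$. The permutation from $L_3$ to $L_4$ has sign $\prod s(c)$. Hence~\eqref{eq:sign} is the sign of the permutation from $L_1$ to $L_4$.

We may reorder the pairs in $L_1$ and in $L_4$ without changing this sign, so we group them by cycles. Let a marked cycle have entries $i_1,\dots,i_r$ and exits $o_j=\mu(i_j)$. It appears in the two lists as
\[
i_1\,o_1\;\,i_2\,o_2\;\cdots\;i_r\,o_r
\qquad\text{and}\qquad
o_1\,i_2\;\,o_2\,i_3\;\cdots\;o_r\,i_1 .
\]
These differ by a cyclic shift of $2r$ items, which is odd. So each marked cycle contributes one factor $-1$. \qed
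\end{proof}

\begin{proof}[of Proposition~\ref{prop:bound}]
\emph{Removing the odd variables.} Suppose there are $2r$ odd variables. Write $P=P_0+P_1$, where $P_0$ collects the monomials without odd variables. Each monomial of $P_1$ has at least two odd letters, so $P_1^{r+1}=0$. Since $P_0$ commutes with everything,
\[
\Proot P^{n+r}=\Bigl(\sum_{j=0}^r\binom{n+r}{j}\Proot P_1^{\,j}P_0^{\,r-j}\Bigr)P_0^{\,n}.
\]
The value of $\Ex$ on a monomial is the product of its values on the odd part and on the even part. Apply it to the odd parts. We obtain a computable polynomial $C$, in $n$ and the even variables $u_1,\dots,u_d$, such that
\[
A(n):=\Ex[\Proot P^{n+r}]=\Ex[G_n],\qquad\text{where } G_n=C(n,u)\,P_0(u)^n .
\]

\emph{Integration by parts.} Let $u_i^*$ be the partner of $u_i$, so that $z_c^*=\bar z_c$ and $\bar z_c^*=z_c$. Define operators $D_i=\partial/\partial u_i-u_i^*$ on $\mathbb Q[u]$. They commute with each other. Moreover, $\Ex[D_ig]=0$ for every polynomial $g$. Indeed,
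\[
(\partial/\partial z-\bar z)\,z^a\bar z^b=a\,z^{a-1}\bar z^b-z^a\bar z^{b+1}.
\]
By~\eqref{eq:wick}, both terms have value zero unless $a=b+1$, and then both have value $a!$.

Applying this fact to $u^\eta g$, for a multi-index $\eta$, gives $\Ex[u^\eta D_ig]=-\eta_i\,\Ex[u^{\eta}u_i^{-1}g]$, where the right side is zero if $\eta_i=0$. By iteration,
\begin{equation}\label{eq:parts}
\Ex[u^\eta D^\nu g]=0\ \text{ unless }\nu\le\eta\text{ componentwise},\qquad
\Ex[u^\eta D^\eta g]=(-1)^{|\eta|}\,\eta!\;\Ex[g].
\end{equation}

\emph{A linear dependence.} All degrees below are in $u$, and the zero polynomial has degree $0$. Put $\gamma=2\deg P_0+\deg C+1$ and $L=\gamma^d$. For $k\geq1$ we have
\[
D_i(P_0^{\,k}g)=P_0^{\,k-1}\bigl(k\,g\,\partial P_0/\partial u_i+P_0D_ig\bigr).
\]
Consequently, for $|\nu|\le L$ and $0\le j\le L$, we can compute a polynomial $H_{\nu,j}(n,u)$ such that
\[
D^\nu G_{n+j}=P_0^{\,n-L}H_{\nu,j}(n,u)\qquad\text{for all integers }n\ge L .
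\]
Its degree is at most $(L+j)\deg P_0+\deg C+|\nu|\le\gamma L$.

There are $(L+1)\binom{L+d}{d}$ pairs $(\nu,j)$. The polynomials of degree at most $\gamma L$ form a vector space over $\mathbb Q(n)$ of dimension
\[
\binom{\gamma L+d}{d}\le\gamma^d\binom{L+d}{d}<(L+1)\binom{L+d}{d}.
\]
So linear algebra yields polynomials $b_{\nu,j}\in\mathbb Z[n]$, not all zero, with $\sum b_{\nu,j}H_{\nu,j}=0$. Therefore
\[
\sum_{\nu}D^\nu\Bigl(\sum_{j}b_{\nu,j}(n)\,G_{n+j}\Bigr)=0\qquad\text{for all integers }n\ge L .
\]

\emph{The recurrence.} Choose $\eta$ with $|\eta|$ minimal such that some $b_{\eta,j}$ is nonzero. Multiply the last identity by $u^\eta$ and apply $\Ex$. Any other index $\nu$ with a nonzero coefficient has $|\nu|\ge|\eta|$ and $\nu\neq\eta$, hence $\nu\not\le\eta$. By~\eqref{eq:parts}, only $\nu=\eta$ remains, and we get
\[
\sum_{j=0}^{L}b_{\eta,j}(n)\,A(n+j)=0\qquad\text{for all integers }n\ge L .
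\]
Let $j_0$ be the largest $j$ with $b_{\eta,j}\ne0$. Let $n_0\ge L$ exceed every integer root of $b_{\eta,j_0}$. For $n\ge n_0$, the recurrence expresses $A(n+j_0)$ as a linear combination of earlier terms. So if $A(n)=0$ for all $n<n_0+j_0$, then $A$ vanishes identically. We may take $B=n_0+j_0+r$. \qed
\end{proof}

\paragraph{\bfseries Deciding and proving}

\begin{proof}[of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:normal} and~\ref{prop:tiles}, the assertion has a finite model if and only if $N(n)\ne0$ for some $n$ and one of finitely many tile problems. By Propositions~\ref{prop:moment} and~\ref{prop:bound}, it suffices to test $n<B$. This is what Figure~\ref{fig:alg} does.

The procedure consists of a fixed number of stages. They enumerate labels, frames, stars and markings, decompose Presburger sets, solve a linear system of the size given above, and expand polynomials. Each has elementary cost. The number $B$ is elementary too, because a nonzero integer root of an integer polynomial divides its lowest nonzero coefficient. \qed
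\end{proof}

\begin{proof}[of Theorem~\ref{thm:sl}]
\emph{Spatial formulas.} The set $\mathit{Reach}_G(a,b)$ is defined by $\langle\mathcal A\rangle(x)$ for an automaton with two states. The initial state has a loop labelled $x\ne b\land\bigvee_{f\in G}f(y,x)$, and a transition to the final state labelled $x=y\land x=a\land x\ne b$.

For each spatial formula $\Sigma$ we construct a sentence $\mathit{ok}_\Sigma$ and a set of cells, its \emph{footprint}, given by one formula in $x$ for each field. They have the following property: some subheap of $h$ satisfies $\Sigma$ if and only if $\mathit{ok}_\Sigma$ holds, and then the only such subheap is the restriction of $h$ to the footprint.
\begin{itemize}
\item For $\f{emp}$, the sentence is true and the footprint is empty. For $\f{next}_f(a,b)$, the sentence is $f(a,b)$ and the footprint is $\{(a,f)\}$.
\item For $\f{graph}_G(a,b)$, the footprint is $\mathit{Reach}_G(a,b)\times G$. The sentence says that all these cells are allocated.
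\item For $\f{tree}_G(a,b)$, the footprint is the same. The sentence also says that no cell of the footprint holds $a$, and that no object other than $b$ is held by two of its cells. These conditions say that the reachable objects form a tree with root $a$, and they can be written with counting quantifiers.
\item For $\Sigma_1\uplus\Sigma_2$, we conjoin the sentences and unite the footprints. For $\Sigma_1\ast\Sigma_2$, the sentence also says that the two footprints are disjoint.
\end{itemize}
So $\Sigma$ is equivalent to the sentence saying that $\mathit{ok}_\Sigma$ holds and that the footprint is the domain of $h$. As this is an equivalence, it may be used under negation.

\smallskip
\emph{The background theory.} We are left with a side condition. Let $\theta_1,\dots,\theta_r$ be the formulas of $T$ that occur in unary atoms. The \emph{profile} of a data value is the set of those $\theta_j$ that it satisfies. We enumerate all choices of
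\begin{itemize}
\item truth values for the formulas of $T$ that occur outside assertions;
\item the equalities and disequalities between pointer variables;
\item the set $S$ of profiles that occur on objects; and
\item a profile for each pointer variable.
\end{itemize}
Each choice gives two independent tests.

The first test uses Theorem~\ref{thm:main}. We substitute the chosen truth values, and treat each $\theta_j(\mathit{data}(x))$ as an uninterpreted predicate. We add that the fields are partial functions, that exactly the profiles in $S$ occur, and that the constants have the chosen equalities, disequalities and profiles.

The second test is a satisfiability query to $T$. It asserts the chosen truth values, equalities and disequalities. Each term $\mathit{data}(a)$ is replaced by a fresh variable $d_a$, which must have the profile chosen for $a$, and $d_a=d_b$ is asserted whenever $a=b$ was chosen. For each $\sigma\in S$, a fresh variable $d_\sigma$ must have profile $\sigma$.

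A model of the side condition determines a choice that passes both tests. Conversely, suppose a choice passes both. In the finite structure from the first test, rename each constant's element to its address from the second test, and rename the other elements to distinct unused integers. Give the object $a$ the data value $d_a$. Give every other object the value $d_\sigma$ for its profile $\sigma$. This is a model of the side condition. \qed
\end{proof}

\section{Consequences}\label{sec:cons}

Theorem~\ref{thm:main} answers questions that do not mention separation logic.

\begin{corollary}
Finite satisfiability of $\Ctwo$ is decidable when any number of its binary relations are required to be successor relations of linear orders, or child relations of ranked or unranked forests. This remains true with Presburger constraints on the sizes of unary predicates.
\end{corollary}

\begin{proof}
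A relation on a finite set is the child relation of a forest exactly when every element has at most one parent and reaches, by parent steps, an element without a parent. Bounds on the number of children are expressible in $\Ctwo$. A successor relation is a forest with one root in which every element has at most one child. All these conditions are assertions. \qed
\end{proof}

The description logic $\mathcal{ZOIQ}$~\cite{CEO09} has nominals, inverse roles, safe Boolean combinations of roles, self-loop concepts, number restrictions on simple roles, and regular expressions over roles. To our knowledge, finite satisfiability was previously known to be decidable only for fragments of it, such as those of~\cite{JLZ20}.

\begin{corollary}
Finite satisfiability of $\mathcal{ZOIQ}$ knowledge bases is decidable. So is finite satisfiability of propositional dynamic logic with converse, nominals and graded modalities on atomic programs and their converses.
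\end{corollary}

\begin{proof}
Apply the standard translation into formulas with one free variable. Nominals become constants, simple roles become quantifier-free formulas in $x$ and $y$, and number restrictions become counting quantifiers. A concept $\exists\pi.C$, with $\pi$ a regular expression, becomes $\langle\mathcal A\rangle(x)$ for an automaton that reads $\pi$ and then tests $C$. Concept inclusions, inclusions of simple roles and ground facts become sentences. Dynamic logic is translated in the same way. \qed
\end{proof}

For verification it is useful that assertions are closed under pointer updates. The assertion that holds before an assignment $a.f:=b$ is obtained by replacing each atom $f(v,w)$, also inside automata, with
\[
(v=a\land w=b)\lor(v\ne a\land f(v,w)).
\]
No special rule for updating reachability is needed.

The form of the reachability construct is essential. It has one free variable: it says that some path starts at $x$. If transitive closure may instead relate the two variables $x$ and $y$, then finite satisfiability is undecidable even without counting~\cite{GOR99}.

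\section{Conclusion}\label{sec:end}

We have shown that two-variable logic with counting, regular reachability and cardinality constraints is decidable on finite structures. As a result, separation logic over any number of overlaid lists, trees and graphs can be combined with a theory that quantifies over the same pointers, in addition to an SMT theory of data. The procedure never has to identify why a formula is unsatisfiable. Global obstructions, such as the parity argument of Section~\ref{sec:ill}, appear as cancellations in an exact count.

Two questions remain. Our upper bound is elementary but far above the NEXPTIME complexity of $\Ctwo$~\cite{Pra05}, and we do not know whether the gap is real. Counting also says nothing about infinite models, so unrestricted satisfiability of $\mathcal{ZOIQ}$ is not settled here.

\end{document}
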